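\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\can}{\mathrel{\triangleright}}
\newcommand{\den}[1]{[\![#1]\!]}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cU}{\mathcal U}

\title{Logical Relations Characterize Lambda Definability\\ over Infinite Base Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the full type hierarchy over an infinite set. We prove that an
element of any type is definable in the simply typed lambda calculus if and
only if it is invariant under all binary logical relations. Plotkin proved
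this for types of rank at most two and left the general case open. In fact it
suffices to require invariance under the relations induced by the surjections
of the base set onto itself. The result extends to several base types. It
implies that every relationally parametric family of set-theoretic functionals
of a simple type is the denotation of a term.
\end{abstract}

\section{Introduction}

The full type hierarchy over a set is the most familiar model of the simply
typed lambda calculus. Only few of its elements are denoted by closed terms,
and one would like to recognize them without referring to syntax. A term cannot
inspect the elements of the base set, so its denotation is fixed by all
permutations of this set. L\"auchli~\cite{Lauchli70} based a completeness
theorem for intuitionistic logic on such invariance. As a test for
definability, however, permutations are too weak, since they do not exclude
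case distinctions on equality.

In 1973 Plotkin~\cite{Plotkin73,Plotkin80} replaced permutations by relations,
lifted to all types by the rule that related functions send related arguments
to related results. Every definable element is invariant under these
\emph{logical relations}. For an infinite base set, Plotkin proved the converse
at types of rank at most two, where the arguments of a functional are base
elements and first-order functions. He left open whether the converse holds at
all types. To cover all types he introduced a second kind of relation, indexed
by the worlds of a Kripke frame.

Later characterizations also change the relations or the model.
Statman~\cite{Statman82,Statman85} developed the theory of invariance and
characterized the definable elements of a model by invariance in an extension
of the model with indeterminates. Jung and Tiuryn~\cite{JungTiuryn93} obtained
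a characterization for all Henkin models from Kripke relations of varying
arity. Their method was carried over to cartesian closed categories by
Alimohamed~\cite{Alimohamed95}, to PCF by O'Hearn and
Riecke~\cite{OHearnRiecke95}, and to sum types by Fiore and
Simpson~\cite{FioreSimpson99}. Atkey~\cite{Atkey09} used Kripke relations to
prove that a polymorphic encoding of syntax with binders contains no unintended
elements. In each case the worlds record the variables that become available
under a binder.

For finite base sets the original question has a negative answer.
Loader~\cite{Loader01} showed that definability in these hierarchies is
undecidable, so it cannot be captured by any effective invariance test. This
result does not apply to infinite base sets. To our knowledge the question has
remained open there.

In this paper we answer it positively. Over an infinite base set, invariance
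under ordinary binary logical relations implies definability at every type
(Theorem~\ref{thm:main}). The proof needs much less than the full hypothesis:
it only uses the relations induced by surjections. Such relations appear in
Friedman's completeness proof~\cite{Friedman75} and, for hierarchies with a
fixed type of truth values, in Feferman's account of logical
operations~\cite{Feferman99}.

Our proof resembles in outline the model construction of Brown and
Smolka~\cite{BrownSmolka10}. A tableau branch does not determine the values of
its terms. Brown and Smolka therefore relate a term to all its possible values,
by a logical relation that they call a value system. They prove a compatibility
lemma and then show that pairwise compatible terms have a common value. Since
they argue by induction on types, binders play almost no role, and for their
first-order fragment they reach models with full function spaces.

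We go in the opposite direction, from a value to a term.
Given an invariant functional, we want to know which of its arguments it calls
first, and with which parameters. We cannot make the arguments report their
parameters, because these range over sets larger than the base set. But we can
make them report a \emph{color} of the parameters, taken from a set no larger
than the base set. Each coloring leaves a set of possible calls. We show that
these sets are pairwise compatible, and then that they have exactly one common
element. Its components are again invariant, and they are smaller in a suitable
sense. This yields a term.

Two ideas are borrowed. Coherent choices of blocks from partitions give
ultrafilters, as in the work of Galvin and Horn~\cite{GalvinHorn70}, and our
proof that there is a common call is Ulam's argument~\cite{Ulam30} that
exponentiation does not lead to a measurable cardinal. The last step, a
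decomposition followed by induction on a size, follows the pattern of the
definability proofs in game semantics~\cite{AJM00,HylandOng00}.

Finally, we derive the definability of parametric families in the sense of
Reynolds~\cite{Reynolds83}, and we treat base sets of different cardinalities.

\section{Basic Definitions}

We work in ZFC. Fix a nonempty countable set of \emph{base types}
($\beta$, $\gamma$). \emph{Types} ($\sigma$, $\tau$) are built from base types
with the arrow $\to$, which associates to the right. Every type can be written
uniquely as $\sigma_1\to\dots\to\sigma_n\to\beta$ with $n\ge0$. \emph{Terms}
are the terms of the simply typed lambda calculus without constants.

A \emph{frame} $X$ consists of a nonempty set $X_\beta$ for every base type. It
is extended to all types by letting $X_{\sigma\to\tau}$ be the set of all
functions from $X_\sigma$ to $X_\tau$. Thus all our frames are full. A closed
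term $t$ of type $\sigma$ has a denotation $\den t^X\in X_\sigma$, and an
element of $X_\sigma$ is \emph{definable} if it is such a denotation.

Throughout, $\kappa$ is an infinite cardinal. A \emph{$\kappa$-frame} is a
frame whose base sets all have cardinality $\kappa$. With one base type, these
are exactly the hierarchies of Plotkin's question. We put
$\beth_0(\kappa)=\kappa$ and $\beth_{m+1}(\kappa)=2^{\beth_m(\kappa)}$.

\begin{prop}\label{prop:card}
Let $X$ be a $\kappa$-frame and $\sigma$ a type. Then $X_\sigma$ is infinite,
and $|X_\sigma|\le\beth_m(\kappa)$ for some natural number $m$.
\end{prop}

\begin{proof}
By induction on $\sigma$, using $\lambda^\lambda=2^\lambda$ for infinite
$\lambda$.
\end{proof}

A \emph{map} $p\colon X\to Y$ between frames is a family of functions
$p_\beta\colon X_\beta\to Y_\beta$. It is a \emph{surjection} or a
\emph{bijection} if all its components are. We omit type indices when they can
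be inferred.

\section{Value Systems}

A \emph{value system} $R$ from a frame $X$ to a frame $Y$ is a family of
relations $R_\beta\subseteq X_\beta\times Y_\beta$. It induces a relation
$\can_R$ between $X_\sigma$ and $Y_\sigma$ for every type $\sigma$. At a base
type this relation is $R_\beta$, and at a function type
\[
  f\can_R g \quad\text{iff}\quad fa\can_R gb \text{ whenever } a\can_R b.
\]
If $a\can_R b$, we call $b$ a \emph{possible value} of $a$. So a value system
is just a binary logical relation. In~\cite{BrownSmolka10} the objects on the
left are terms, while here they are elements of a frame. An element $f$ of
$X_\sigma$ is \emph{invariant} under a value system $R$ from $X$ to $X$ if
$f\can_R f$. The following fact is the basic lemma of logical
relations~\cite{Plotkin80,Statman85}.

\begin{prop}\label{prop:basic}
If $R$ is a value system from $X$ to $Y$ and $t$ is a closed term, then
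$\den t^X\can_R\den t^Y$.
\end{prop}

We regard a map as a value system by taking the graphs of its components. For a
bijection $g$, the relation $\can_g$ is at every type the graph of a bijection
$g_\sigma$, where $g_{\sigma\to\tau}f=g_\tau\circ f\circ g_\sigma^{-1}$. For
the identity map it is equality.

A \emph{retraction} from $Y$ to $X$ is a pair of maps $\pi\colon Y\to X$ and
$\iota\colon X\to Y$ such that $\pi\circ\iota$ is the identity. It induces total
functions $\dn\colon Y_\sigma\to X_\sigma$ and $\up\colon X_\sigma\to Y_\sigma$.
At base types they are $\pi$ and $\iota$, and at function types
\[
  (\dn g)\,a=\dn(g(\up a)),\qquad (\up f)\,b=\up(f(\dn b)).
\]

\begin{lem}[Retraction]\label{lem:retraction}
For every retraction $(\pi,\iota)$ and at every type:
\begin{enumerate}
\item $\up a\can_\pi a$.
\item If $b\can_\pi a$, then $\dn b=a$.
\end{enumerate}
\end{lem}

\begin{proof}
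We prove both claims together by induction on the type. At base types they hold
by definition. Consider a type $\sigma\to\tau$.

For (1), let $f\in X_{\sigma\to\tau}$ and $b\can_\pi a$. By (2) at $\sigma$ we
have $(\up f)b=\up(fa)$, and by (1) at $\tau$ this has the possible value $fa$.

For (2), let $g\can_\pi f$ and $a\in X_\sigma$. By (1) at $\sigma$ we have
$g(\up a)\can_\pi fa$. By (2) at $\tau$ we get $(\dn g)a=fa$.
\end{proof}

Every surjection is the first component of a retraction. So we recover an
observation of Friedman~\cite{Friedman75}.

\begin{prop}[Functionality]\label{prop:functional}
Let $p\colon X\to Y$ be a surjection. Under $\can_p$, every element of
$X_\sigma$ has at most one possible value, and every element of $Y_\sigma$ is a
possible value of some element of $X_\sigma$.
\end{prop}

\begin{lem}[Naturality]\label{lem:natural}
Let $(\pi,\iota)$ be a retraction from $Y$ to $X$ and $(\pi',\iota')$ a
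retraction from $Y'$ to $X'$. Let $p\colon X\to X'$ and $s\colon Y\to Y'$ be
maps with $\pi'\circ s=p\circ\pi$ and $s\circ\iota=\iota'\circ p$. Then at every
type:
\begin{enumerate}
\item If $b\can_s b'$, then $\dn b\can_p\dn b'$.
\item If $a\can_p a'$, then $\up a\can_s\up a'$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction on the type. At base types the claims are the two equations.
Consider a type $\sigma\to\tau$.

For (1), let $g\can_s g'$ and $a\can_p a'$. By (2) at $\sigma$ we have
$g(\up a)\can_s g'(\up a')$. By (1) at $\tau$ we get
$(\dn g)a\can_p(\dn g')a'$.

For (2), let $f\can_p f'$ and $b\can_s b'$. By (1) at $\sigma$ we have
$f(\dn b)\can_p f'(\dn b')$. By (2) at $\tau$ we get
$(\up f)b\can_s(\up f')b'$.
\end{proof}

\section{Uniform Families}

We will replace base sets by products and quotients of the same cardinality. It
is convenient to have the given functional available on all of them. A
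\emph{uniform family} $F$ of type $\sigma$ assigns to every $\kappa$-frame $X$
an element $F^X\in X_\sigma$ such that $F^X\can_p F^Y$ for every surjection
$p\colon X\to Y$ of $\kappa$-frames. Such a family is determined by any one of
its members, so it does no harm that the $\kappa$-frames form a proper class.

\begin{prop}\label{prop:family}
Let $X$ be a $\kappa$-frame and let $f\in X_\sigma$ be invariant under all
surjections $X\to X$. Then $f=F^X$ for some uniform family $F$.
\end{prop}

\begin{proof}
For a $\kappa$-frame $Y$ put $F^Y=g_\sigma f$, where $g\colon X\to Y$ is a
bijection. The choice of $g$ does not matter since $f$ is invariant under
bijections. Let $p\colon Y\to Z$ be a surjection of $\kappa$-frames, and let
$g\colon X\to Y$ and $h\colon X\to Z$ be bijections. Then
$p_0=h^{-1}\circ p\circ g$ is a surjection $X\to X$. By induction on types,
$a\can_{p_0}b$ holds iff $ga\can_p hb$. Hence $f\can_{p_0}f$ gives
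$F^Y\can_p F^Z$.
\end{proof}

Until the end of Section~\ref{sec:decomposition}, all frames are
$\kappa$-frames and $F$ is a fixed uniform family of type
\[
  \sigma_1\to\dots\to\sigma_n\to\beta,
  \qquad\text{where}\qquad
  \sigma_i=\tau_{i1}\to\dots\to\tau_{im_i}\to\beta_i .
\]

A \emph{call} over $X$ is a tuple $k=(i,b_1,\dots,b_{m_i})$ with $1\le i\le n$
and $b_j\in X_{\tau_{ij}}$. Its \emph{head} is $i$ and its \emph{sort} is
$\beta_i$. We write $K_X$ for the set of calls over $X$. We put $k\can_p k'$ if
the two calls have the same head and their remaining components are related. The
operation $\dn$ acts on calls componentwise and keeps the head. The claims about
$\dn$ in Lemmas~\ref{lem:retraction} and~\ref{lem:natural}, as well as
Proposition~\ref{prop:functional}, then hold for calls.

An \emph{input} over $X$ is a tuple $a=(a_1,\dots,a_n)$ with
$a_i\in X_{\sigma_i}$. It answers the call $k=(i,b_1,\dots,b_{m_i})$ with
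\[
  a(k)=a_i\,b_1\dots b_{m_i}\in X_{\beta_i}.
\]
Since frames are full, we can define an input by prescribing an arbitrary answer
of the right sort for every call. We write $F(a)$ for $F^Xa_1\dots a_n$, and
$a\can_p a'$ if $a_i\can_p a_i'$ for all $i$. Unfolding the definitions, we
obtain for every surjection $p$:
\begin{description}
\item[U1] $a\can_p a'$ iff $p(a(k))=a'(k')$ whenever $k\can_p k'$.
\item[U2] If $a\can_p a'$, then $p(F(a))=F(a')$.
\end{description}

\begin{lem}[Range]\label{lem:range}
Let $a$ be an input over $X$. For every base type $\gamma$ let
$S_\gamma\subseteq X_\gamma$ satisfy $|X_\gamma\setminus S_\gamma|=|X_\gamma|$
and contain $a(k)$ for all calls $k$ of sort $\gamma$. Then $F(a)\in S_\beta$.
\end{lem}

\begin{proof}
Suppose $y=F(a)$ is not in $S_\beta$. By adding a point different from $y$ where
necessary, we may assume that all $S_\gamma$ are nonempty. Let $Y_\gamma$ be the
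quotient of $X_\gamma$ that collapses $S_\gamma$ to one point $z_\gamma$, and
let $p\colon X\to Y$ be the quotient map. Then $Y$ is a $\kappa$-frame. Let $c$
be the input over $Y$ that answers every call of sort $\gamma$ with $z_\gamma$.
By U1 we have $a\can_p c$, so $F(c)=py\neq z_\beta$ by U2.

Let $g\colon Y\to Y$ be a bijection that fixes every $z_\gamma$ and moves $py$.
Then $c\can_g c$ by U1. Hence $g$ fixes $F(c)=py$ by U2, a contradiction.
\end{proof}

Taking all $S_\gamma$ empty, we see that $K_X$ is nonempty.

\section{Possible Calls}

\subsection{Colorings}

A \emph{coloring} over $X$ is a surjective function $q\colon K_X\to C$ with
$|C|\le\kappa$. Any function on $K_X$ with at most $\kappa$ values is regarded
as a coloring onto its image. Given $q$, take a point $*\notin C$ and define a
$\kappa$-frame $X^q$ and a retraction from $X^q$ to $X$:
\[
  X^q_\gamma=X_\gamma\times(C\cup\{*\}),\qquad
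  \pi(x,c)=x,\qquad \iota x=(x,*).
\]
From an input $a$ over $X$ we obtain an input $a^q$ over $X^q$ that attaches the
color of the call to each answer:
\[
  a^q(k)=\bigl(a(\dn k),\,q(\dn k)\bigr).
\]

\begin{prop}\label{prop:color}
$F(a^q)=(F(a),c)$ for some $c\in C$.
\end{prop}

\begin{proof}
If $k\can_\pi k'$, then $\dn k=k'$ by Lemma~\ref{lem:retraction}, and so
$\pi(a^q(k))=a(k')$. Hence $a^q\can_\pi a$ by U1, and the first component of
$F(a^q)$ is $F(a)$ by U2. The second component is in $C$ by
Lemma~\ref{lem:range} with $S_\gamma=X_\gamma\times C$.
\end{proof}

We call this $c$ the \emph{reported color} and denote it by $\chi(a,q)$. The set
of \emph{possible calls} for $a$ under $q$ is
\[
  P(a,q)=\{\,k\in K_X \mid q(k)=\chi(a,q)\,\}.
\]
It is nonempty because $q$ is surjective.

\begin{exa}
Suppose $F$ is the denotation of $\lambda x_1\dots x_n.\,x_it_1\dots t_{m_i}$,
and let $b_j$ be the value of $t_j$ at the input $a$. By
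Proposition~\ref{prop:basic} and Lemma~\ref{lem:retraction}, the operation $\dn$
sends the value of $t_j$ at $a^q$ to $b_j$. So the reported color is always the
color of the call $(i,b_1,\dots,b_{m_i})$. We will show that every uniform
family behaves in this way.
\end{exa}

\begin{lem}[Recoloring]\label{lem:recolor}
Let $p\colon X\to Y$ be a surjection and $a\can_p a'$. Let $q\colon K_X\to C$
and $q'\colon K_Y\to C'$ be colorings, and let $r\colon C\to C'$ satisfy
$r(q(k))=q'(k')$ whenever $k\can_p k'$. Then $r(\chi(a,q))=\chi(a',q')$.
\end{lem}

\begin{proof}
Every color in $C'$ is the color of a call $k'$, and $k'$ is a possible value of
some call by Proposition~\ref{prop:functional}. Hence $r$ is surjective. Extend
$r$ by $r(*)=*$ and define a surjection $s\colon X^q\to Y^{q'}$ by
$s(x,c)=(px,rc)$. The maps $s$ and $p$ satisfy the equations of
Lemma~\ref{lem:natural}. So if $k\can_s k'$, then $\dn k\can_p\dn k'$, and
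therefore
\[
  s(a^q(k))=\bigl(p(a(\dn k)),\,r(q(\dn k))\bigr)
           =\bigl(a'(\dn k'),\,q'(\dn k')\bigr)=(a')^{q'}(k').
\]
By U1 and U2 we get $s(F(a^q))=F((a')^{q'})$. The claim follows by comparing
second components.
\end{proof}

\subsection{Compatibility}

Let $a$ be a fixed input over $X$.

\begin{lem}[Compatibility]\label{lem:compat}
For all colorings $q_1$ and $q_2$ over $X$, the sets $P(a,q_1)$ and $P(a,q_2)$
intersect.
\end{lem}

\begin{proof}
The function $q(k)=(q_1(k),q_2(k))$ is a coloring. Apply
Lemma~\ref{lem:recolor} with the identity for $p$ and each of the two
projections for $r$. This gives $\chi(a,q)=(\chi(a,q_1),\chi(a,q_2))$. So the
nonempty set $P(a,q)$ is contained in both sets.
\end{proof}

\begin{lem}[Common Value]\label{lem:common}
There is exactly one call that belongs to $P(a,q)$ for every coloring $q$.
\end{lem}

\begin{proof}
Let $\cU$ be the collection of all sets $P(a,q)$. We say that $\cU$
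\emph{decides} a cardinal $\lambda$ if every function from $K_X$ to a set of
cardinality at most $\lambda$ has a fiber in $\cU$. By definition, $\cU$ decides
$\kappa$. Suppose $\cU$ decides some $\lambda\ge\kappa$. We show in two steps
that it decides $2^\lambda$.

First, let $A_\xi\in\cU$ for all $\xi<\lambda$. We claim that
$\bigcap_\xi A_\xi\in\cU$. Let $h(k)$ be the least $\xi$ with $k\notin A_\xi$,
and let $h(k)=\lambda$ if there is no such $\xi$. Some fiber of $h$ is in $\cU$.
The fiber over $\xi<\lambda$ is disjoint from $A_\xi$, so it is not in $\cU$ by
Lemma~\ref{lem:compat}. Hence the fiber over $\lambda$ is in $\cU$, and this
fiber is the intersection.

Second, let $h\colon K_X\to\{0,1\}^\lambda$. For every $\xi<\lambda$ there is a
bit $\varepsilon_\xi$ such that
$\{k\mid h(k)(\xi)=\varepsilon_\xi\}$ is in $\cU$. By the first step the
intersection of these sets is in $\cU$. It is the fiber of $h$ over
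$(\varepsilon_\xi)_{\xi<\lambda}$.

Thus $\cU$ decides $\beth_m(\kappa)$ for every natural number $m$. By
Proposition~\ref{prop:card} it decides $|K_X|$. Applying this to the identity
function, we find a call $k$ with $\{k\}\in\cU$. By Lemma~\ref{lem:compat}, $k$
belongs to every member of $\cU$. No other call belongs to the member $\{k\}$.
\end{proof}

We call this call the \emph{principal call} of $a$ and denote it by $k_a$. Thus
\begin{equation}\label{eq:principal}
  \chi(a,q)=q(k_a)\qquad\text{for every coloring } q.
\end{equation}

\section{Decomposition}\label{sec:decomposition}

We now establish three properties of principal calls. The principal call
produces the result of $F$, it respects surjections, and its head does not
depend on the input.

\begin{lem}[Evaluation]\label{lem:eval}
The call $k_a$ has sort $\beta$, and $a(k_a)=F(a)$.
\end{lem}

\begin{proof}
Let $y=F(a)$. Put $q(k)=1$ if $k$ has sort $\beta$ and $a(k)=y$, and put
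$q(k)=0$ otherwise. Let $C$ be the image of $q$, and define
\[
  S_\beta=\{\,(x,c)\in X_\beta\times C\mid c=1\text{ iff }x=y\,\},
  \qquad S_\gamma=X_\gamma\times C\quad(\gamma\neq\beta).
\]
Every answer of $a^q$ lies in the set of its sort, and the complement of each of
these sets contains all pairs $(x,*)$. By Lemma~\ref{lem:range} and
Proposition~\ref{prop:color} we have $(y,\chi(a,q))\in S_\beta$. So
$\chi(a,q)=1$, and $q(k_a)=1$ by~\eqref{eq:principal}.
\end{proof}

\begin{lem}[Invariance]\label{lem:invariance}
If $p\colon X\to Y$ is a surjection and $a\can_p a'$, then $k_a\can_p k_{a'}$.
\end{lem}

\begin{proof}
If $n=1$ and $m_1=0$, there is only one call and the claim is trivial. Otherwise
there are at least two calls over $Y$. Let $q'$ be the characteristic function
of $\{k_{a'}\}$ on $K_Y$, and let $q$ be the characteristic function of
$\{k\mid k\can_p k_{a'}\}$ on $K_X$. By Proposition~\ref{prop:functional} we
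have $q(k)=q'(k')$ whenever $k\can_p k'$, and both functions are onto $\{0,1\}$.
Lemma~\ref{lem:recolor} with the identity for $r$, together
with~\eqref{eq:principal}, gives $q(k_a)=q'(k_{a'})=1$.
\end{proof}

\begin{lem}[Head]\label{lem:head}
All principal calls, over all $\kappa$-frames, have the same head.
\end{lem}

\begin{proof}
Let $a$ be an input over $X$ and $a'$ an input over $X'$. Define a
$\kappa$-frame $Z$ by $Z_\gamma=X_\gamma\times X'_\gamma$. Extend the two
projections $\pi$ and $\pi'$ to retractions, with induced operations $\dn$ and
$\dn'$. Define an input $c$ over $Z$ by
\[
  c(k)=\bigl(a(\dn k),\,a'(\dn' k)\bigr).
\]
By Lemma~\ref{lem:retraction} and U1 we have $c\can_\pi a$ and
$c\can_{\pi'}a'$. By Lemma~\ref{lem:invariance}, both $k_a$ and $k_{a'}$ have
the head of $k_c$.
\end{proof}

\begin{thm}[Decomposition]\label{thm:decomposition}
There are an index $i$ with $\beta_i=\beta$ and uniform families $F_j$ of type
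$\sigma_1\to\dots\to\sigma_n\to\tau_{ij}$, for $1\le j\le m_i$, such that
\[
  F^Xa_1\dots a_n=a_i\,(F_1^Xa_1\dots a_n)\dots(F_{m_i}^Xa_1\dots a_n)
\]
for every $\kappa$-frame $X$ and every input $a$ over $X$.
\end{thm}

\begin{proof}
Let $i$ be the head given by Lemma~\ref{lem:head}. If
$k_a=(i,b_1,\dots,b_{m_i})$, put $F_j^Xa_1\dots a_n=b_j$. This defines an
element $F_j^X$ because $X$ is full. The families $F_j$ are uniform by
Lemma~\ref{lem:invariance}. The remaining claims are Lemma~\ref{lem:eval}.
\end{proof}

\section{Definability}

It remains to show that repeated decomposition terminates. Let $N$ be the
$\kappa$-frame whose base sets are the ordinal $\kappa$. For $x<\kappa$ let
$\nu(x)=x$ if $x$ is a natural number and $\nu(x)=0$ otherwise. By induction on
$\sigma=\sigma_1\to\dots\to\sigma_n\to\beta$ we define an element
$e_\sigma\in N_\sigma$ and a natural number $\norm f$ for every $f\in N_\sigma$:
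\[
  e_\sigma\,b_1\dots b_n=1+\norm{b_1}+\dots+\norm{b_n},
  \qquad
  \norm f=\nu(f\,e_{\sigma_1}\dots e_{\sigma_n}).
\]
Note that $\norm{f\,e_\sigma}=\norm f$ for every $f\in N_{\sigma\to\tau}$.

\begin{lem}\label{lem:term}
For every uniform family $F$ there is a closed term $t$ such that
$F^X=\den t^X$ for all $\kappa$-frames $X$.
\end{lem}

\begin{proof}
By induction on $\norm{F^N}$, for all types at once. Take $i$ and
$F_1,\dots,F_{m_i}$ from Theorem~\ref{thm:decomposition}. Evaluating the
decomposition at the input $(e_{\sigma_1},\dots,e_{\sigma_n})$ over $N$ gives
\[
  \norm{F^N}
  =1+\sum_{j=1}^{m_i}\norm{F_j^Ne_{\sigma_1}\dots e_{\sigma_n}}
  =1+\sum_{j=1}^{m_i}\norm{F_j^N}.
\]
So the inductive hypothesis provides a closed term $t_j$ for each $F_j$. By
Theorem~\ref{thm:decomposition}, the term
\[
  t=\lambda x_1\dots x_n.\;x_i\,(t_1x_1\dots x_n)\dots(t_{m_i}x_1\dots x_n)
\]
denotes $F^X$ in every $\kappa$-frame $X$.
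\end{proof}

\begin{thm}[Definability]\label{thm:main}
Let $X$ be a frame whose base sets have the same infinite cardinality, let
$\sigma$ be any type, and let $f\in X_\sigma$. The following are equivalent:
\begin{enumerate}
\item $f$ is definable.
\item $f$ is invariant under all binary logical relations on $X$.
\item $f$ is invariant under all surjections $X\to X$.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop:basic} shows that (1) implies (2), and (3) is a special
case of (2). Proposition~\ref{prop:family} and Lemma~\ref{lem:term} show that
(3) implies (1).
\end{proof}

Two standard examples show the limits of the theorem. Both have the type
$\beta\to\beta\to\beta\to\beta$, whose only definable elements are the three
projections.

\begin{exa}
Surjections cannot be replaced by bijections or injections. Let $f\,x\,y\,z$ be
$z$ if $x=y$ and $x$ otherwise. Then $f$ is invariant under every value system
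given by partial injective functions. It is not a projection.
\end{exa}

\begin{exa}
The base sets must be infinite. Let $X_\beta=\{0,1\}$ and let $f$ be the
majority function. Given three pairs, at least two of them carry the majority
value of the first coordinate, and at least two carry that of the second. So one
of the pairs carries both. Hence $f$ is invariant under all binary logical
relations. It is not a projection.
\end{exa}

\section{Parametricity and Unequal Base Sets}

In the set-theoretic reading of Reynolds~\cite{Reynolds83}, a polymorphic
element of type $\sigma$ has an instance in every frame, and any two instances
are related by every value system. Such a family is always given by a single
term. Again surjections are enough.

\begin{thm}[Parametricity]\label{thm:parametric}
Let $F$ assign to every frame $X$ an element $F^X\in X_\sigma$ such that
$F^X\can_p F^Y$ for all surjections $p\colon X\to Y$. Then there is a closed
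term $t$ such that $F^X=\den t^X$ for all frames $X$.
\end{thm}

\begin{proof}
For every infinite $\kappa$, Lemma~\ref{lem:term} gives a term $t_\kappa$ that
denotes $F$ in all $\kappa$-frames. Let $Y$ be a frame whose base sets have
cardinality at most $\kappa$, and take a surjection $p\colon X\to Y$ from a
$\kappa$-frame. Then $F^X=\den{t_\kappa}^X$ has the possible values $F^Y$ and
$\den{t_\kappa}^Y$, the latter by Proposition~\ref{prop:basic}. They are equal
by Proposition~\ref{prop:functional}.

There are only countably many terms. So some term $t$ can be taken as $t_\kappa$
for arbitrarily large $\kappa$, and this term denotes $F$ in every frame.
\end{proof}

\begin{exa}
The long normal closed terms of type
$((\beta\to\beta)\to\beta)\to(\beta\to\beta\to\beta)\to\beta$ are the codes of
the closed untyped lambda terms in higher-order abstract syntax. By
Theorem~\ref{thm:parametric}, every parametric family of this type denotes such
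a code. So in the set-theoretic semantics this part of Atkey's adequacy
theorem~\cite{Atkey09} holds without Kripke relations.
\end{exa}

We turn to a single frame with base sets of different sizes. We use two
classical facts about measurable cardinals, which are uncountable by
definition~\cite[Chapter~10]{Jech03}. If a set $K$ carries a nonprincipal
ultrafilter that is closed under intersections of $\kappa$ members, then there
is a measurable cardinal $\mu$ with $\kappa<\mu\le|K|$. Moreover, if $\mu$ is
measurable and $\lambda<\mu$, then $2^\lambda<\mu$.

\begin{thm}\label{thm:unequal}
The equivalence in Theorem~\ref{thm:main} holds for every frame $X$ with
infinite base sets, provided there is no measurable cardinal $\mu$ with
$|X_\beta|<\mu\le|X_\gamma|$ for base types $\beta$ and $\gamma$.
\end{thm}

\begin{proof}
Let $\kappa_\gamma=|X_\gamma|$, and let $\kappa$ be the least of these
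cardinals. We repeat the development, now calling $Y$ a $\kappa$-frame if
$|Y_\gamma|=\kappa_\gamma$ for all $\gamma$. Colorings still have at most
$\kappa$ colors, and we take $N_\gamma=\kappa_\gamma$. The quotient in
Lemma~\ref{lem:range}, the frames $X^q$, and the product in
Lemma~\ref{lem:head} have the required cardinalities. The only argument that
changes is the use of the bound of Proposition~\ref{prop:card} in
Lemma~\ref{lem:common}.

Consider the collection $\cU$ in that proof. It contains a subset of $K_X$ or
its complement, any two of its members intersect, and by the first step it is
closed under intersections of $\kappa$ members. So it is an ultrafilter with
this closure property. Suppose it is nonprincipal. Then there is a measurable
$\mu$ with $\kappa<\mu\le|K_X|$. Only finitely many base types occur in the type
of $F$, so $|K_X|\le\beth_m(\kappa_\gamma)$ for some $\gamma$ and $m$. Hence
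$\mu\le\kappa_\gamma$, contrary to the assumption. Thus $\cU$ contains a
singleton, which is all that the proof requires.
\end{proof}

\section{Conclusion}

We have shown that ordinary binary logical relations characterize lambda
definability in the full type hierarchy over an infinite set, at all types.
Kripke worlds and varying arities are not needed for these models, and among the
binary relations the graphs of surjections suffice. The variables that a Kripke
world would record appear in our proof as additional arguments of the families
produced by decomposition.

The infinity of the base set is essential in two ways. It provides room to
attach colors to base values, and it provides the natural numbers that bound the
decomposition. Fullness lets us prescribe the answers of an input freely and
collect the principal calls into new functionals. Our proof therefore says
nothing about arbitrary Henkin models. For several base types one case also
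remains open: we do not know whether the characterization holds when a
measurable cardinal separates two of the base sets.

\begin{thebibliography}{99}\small

\bibitem{AJM00}
S.~Abramsky, R.~Jagadeesan, and P.~Malacaria.
Full abstraction for PCF.
\emph{Information and Computation}, 163(2):409--470, 2000.

\bibitem{Alimohamed95}
M.~Alimohamed.
A characterization of lambda definability in categorical models of implicit
polymorphism.
\emph{Theoretical Computer Science}, 146:5--23, 1995.

\bibitem{Atkey09}
R.~Atkey.
Syntax for free: Representing syntax with binding using parametricity.
In \emph{TLCA 2009}, LNCS 5608. Springer, 2009.

\bibitem{BrownSmolka10}
C.~E. Brown and G.~Smolka.
Analytic tableaux for simple type theory and its first-order fragment.
\emph{Logical Methods in Computer Science}, 6(2), 2010.

\bibitem{Feferman99}
S.~Feferman.
Logic, logics, and logicism.
\emph{Notre Dame Journal of Formal Logic}, 40(1):31--54, 1999.

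\bibitem{FioreSimpson99}
M.~Fiore and A.~Simpson.
Lambda definability with sums via Grothendieck logical relations.
In \emph{TLCA 1999}, LNCS 1581. Springer, 1999.

\bibitem{Friedman75}
H.~Friedman.
Equality between functionals.
In \emph{Logic Colloquium}, Lecture Notes in Mathematics 453, pages 22--37.
Springer, 1975.

\bibitem{GalvinHorn70}
F.~Galvin and A.~Horn.
Operations preserving all equivalence relations.
\emph{Proceedings of the American Mathematical Society}, 24:521--523, 1970.

\bibitem{HylandOng00}
J.~M.~E. Hyland and C.-H.~L. Ong.
On full abstraction for PCF: I, II, and III.
\emph{Information and Computation}, 163(2):285--408, 2000.

\bibitem{Jech03}
T.~Jech.
\emph{Set Theory}. Third edition. Springer, 2003.

\bibitem{JungTiuryn93}
A.~Jung and J.~Tiuryn.
A new characterization of lambda definability.
In \emph{TLCA 1993}, LNCS 664, pages 245--257. Springer, 1993.

\bibitem{Lauchli70}
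H.~L\"auchli.
An abstract notion of realizability for which intuitionistic predicate calculus
is complete.
In \emph{Intuitionism and Proof Theory}, pages 227--234. North-Holland, 1970.

\bibitem{Loader01}
R.~Loader.
The undecidability of $\lambda$-definability.
In \emph{Logic, Meaning and Computation: Essays in Memory of Alonzo Church},
pages 331--342. Kluwer, 2001.

\bibitem{OHearnRiecke95}
P.~W. O'Hearn and J.~G. Riecke.
Kripke logical relations and PCF.
\emph{Information and Computation}, 120(1):107--116, 1995.

\bibitem{Plotkin73}
G.~D. Plotkin.
Lambda-definability and logical relations.
Memorandum SAI-RM-4, University of Edinburgh, 1973.

\bibitem{Plotkin80}
G.~D. Plotkin.
Lambda-definability in the full type hierarchy.
In \emph{To H.~B. Curry: Essays on Combinatory Logic, Lambda Calculus and
Formalism}, pages 363--373. Academic Press, 1980.

\bibitem{Reynolds83}
J.~C. Reynolds.
Types, abstraction and parametric polymorphism.
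In \emph{Information Processing 83}, pages 513--523. North-Holland, 1983.

\bibitem{Statman82}
R.~Statman.
Completeness, invariance and $\lambda$-definability.
\emph{Journal of Symbolic Logic}, 47(1):17--26, 1982.

\bibitem{Statman85}
R.~Statman.
Logical relations and the typed $\lambda$-calculus.
\emph{Information and Control}, 65:85--97, 1985.

\bibitem{Ulam30}
S.~Ulam.
Zur Masstheorie in der allgemeinen Mengenlehre.
\emph{Fundamenta Mathematicae}, 16:140--150, 1930.

\end{thebibliography}

\end{document}
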